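# Closed almost toric four-manifolds up to symplectomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leung and Symington classified closed almost toric four-manifolds up to diffeomorphism. We classify them up to symplectomorphism. The main step is to prove that the symplectic form of every almost toric fibration over $S^2$ or $\mathbb{RP}^2$ is Kähler. We deduce exactly which symplectic forms on the K3 and Enriques manifolds are almost toric. We also show that a closed almost toric four-manifold is determined by its smooth type together with the cohomology class of its symplectic form.

## 1. Introduction

An almost toric fibration $f:(X,\omega)\to B$ of a symplectic four-manifold is a Lagrangian fibration with compact connected fibres and only elliptic and nodal (focus-focus) singularities [Sy]. Unless stated otherwise, $X$ is closed and connected. We call a symplectic form *Kähler* if it is a Kähler form for some integrable complex structure.

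### Previously known results

Symington extended Delzant's theorem by showing that the integral affine base determines the symplectic manifold if the base is non-compact or has boundary [Sy, Cor. 5.4]. For closed $X$, Leung and Symington ([Sy, §5.5], [LS]) obtained the following smooth classification.

| Base | Total space, up to diffeomorphism |
|---|---|
| disc | rational surface |
| cylinder, Möbius band | $S^2$-bundle over $T^2$, possibly blown up |
| $S^2$ | K3 surface |
| $\mathbb{RP}^2$ | Enriques surface |
| torus, Klein bottle | torus bundle (there are no singular fibres) |

For the first two rows, Li, Min and Ning proved that a symplectic form is almost toric if and only if $c_1\cdot[\omega]>0$ [LMN]. They ask for such a criterion in the other rows, and speculate that every symplectic class on the Enriques surface is almost toric [LMN, §§1.1, 1.3]. The Lagrangian bundles in the last row were listed, up to fibre-preserving equivalence, by Mishachev, Sepe and Kozlov [Mi, Se, Ko].

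Over $S^2$ and $\mathbb{RP}^2$ the difficulty is that a form built from an affine surface might be exotic. It is conjectured that every symplectic form on K3 is Kähler [Do, Sa]. Hacking and Keating proved this for the almost toric manifolds that they construct from type III Kulikov surfaces [HK]. These have an integral symplectic class and a Lagrangian section.

In the other direction, Lagrangian fibrations on Kähler K3 surfaces have been constructed by hyperkähler rotation (see [GW, LLS]) and by degeneration [CG]. Cohomologous *Kähler* forms are symplectomorphic on K3 [To] and on the Enriques surface [LN].

### New results

**Theorem A.** *Let $f:(X,\omega)\to B$ be an almost toric fibration.*

1. *If $B=S^2$, then $\omega$ is the real part of the holomorphic symplectic form of a complex K3 surface. For another complex structure, it is the Kähler form of a Ricci-flat metric.*
2. *If $B=\mathbb{RP}^2$, then $\omega$ is the Kähler form of a Ricci-flat metric on a complex Enriques surface.*

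No assumption is made on the affine structure, on the class $[\omega]$, or on the existence of a Lagrangian section.

**Theorem B.** *A closed symplectic four-manifold $(X,\omega)$ admits an almost toric fibration if and only if it is symplectomorphic to one of the following:*

1. *a rational surface, or a possibly blown-up $S^2$-bundle over $T^2$, with $c_1\cdot[\omega]>0$;*
2. *a Kähler K3 surface with a class $0\neq F\in H^2(X;\mathbb Z)$ such that $F^2=0$ and $F\cdot[\omega]=0$;*
3. *an arbitrary Kähler Enriques surface;*
4. *a regular Lagrangian torus bundle over the torus or the Klein bottle.*

Items 1 and 4 are the known cases. The new content is necessity in item 2 and both directions in item 3. Sufficiency in item 2 is the usual rotation argument, together with control of the singular fibres.

Every class of positive square on the Enriques manifold is Kähler, for a complex structure without $(-2)$-curves or for its conjugate. So item 3 confirms the speculation of [LMN] for Enriques surfaces.

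**Theorem C.** *Two closed almost toric four-manifolds $(X,\omega)$ and $(X',\omega')$ are symplectomorphic if and only if some diffeomorphism $X\to X'$ pulls $[\omega']$ back to $[\omega]$.*

Let $\Lambda$ be the K3 lattice. Let $O^+(\Lambda)$ be the group of isometries that preserve the orientation of positive 3-planes.

**Corollary D.** *Symplectomorphism classes of almost toric manifolds over $S^2$ correspond bijectively to $O^+(\Lambda)$-orbits of classes $a\in\Lambda_{\mathbb R}$ that have $a^2>0$ and are orthogonal to a nonzero isotropic vector of $\Lambda$. If $[\omega]$ is integral, the manifold is a projective K3 surface, determined up to symplectomorphism by its volume and the divisibility of $[\omega]$.*

Symington's uniqueness statement does not extend verbatim to $S^2$. Adding to $\omega$ the pullback of a 2-form on the base keeps the affine structure [Z2] but moves $[\omega]$ along a line, and this line meets uncountably many orbits. Theorem C and Corollary D are the replacement.

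### Method

We solve
$$d\theta=0,\qquad \theta\wedge\omega=0,\qquad \theta^2=\omega^2. \tag{1}$$
Away from the nodal fibres there are explicit torus-invariant solutions, depending on a large parameter $R$. They express the familiar principle that an affine structure determines a complex structure near a large complex structure limit (compare [KS]).

Near the nodal fibres we glue in the Ooguri–Vafa model [OV], as Gross and Wilson did for holomorphic elliptic fibrations [GW]. We use only two of the three forms of that model. For this reason we need neither a Monge–Ampère metric nor a polarisation on the base. We then remove the gluing error in the formalism of [Do] and [Fo], and the theorems of Siu and Yau supply the third form.

The recent preprint [OA] concerns forms already known to belong to a hypersymplectic triple. It is not used here.

## 2. Nodal fibres

A *nodal disc* is a proper Lagrangian fibration $z:(U,\omega)\to D$ over a disc $D\subset\mathbb C$ centred at $0$, with connected fibres and a single critical point $p$, near which there are smooth complex coordinates satisfying
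$$\omega=\operatorname{Re}(i\,du\wedge dv),\qquad z=uv. \tag{2}$$
This is Symington's normal form after a linear change of coordinates.

The space $U$ retracts onto a pinched torus. Hence $H_1(U)=\mathbb Z$, and a closed 2-form on $U$ is exact if and only if its integral over a fibre vanishes.

The group $T_z^*D$ acts on the fibre over $z$ by time-one Hamiltonian flows. For $z\ne0$ the stabiliser is the *period lattice* $L_z$. It consists of the covectors $Y\mapsto\int_\gamma\iota_{\tilde Y}\omega$, where $\gamma$ is a 1-cycle in the fibre and $\tilde Y$ is a lift of $Y$. By [VN, §3], it is generated by
$$2\pi\operatorname{Re}dz\qquad\text{and}\qquad \operatorname{Re}(i\log z\,dz)+dS,$$
where $S$ is smooth on $D$. The first generator corresponds to the vanishing cycle, and the second to a cycle $\gamma_2$ that generates $H_1(U)$.

**Lemma 1.** *Suppose $(X,\omega)$ is almost toric over a closed surface. Then it has an almost toric fibration over the same surface in which each singular fibre has a neighbourhood that is a nodal disc, with a Lagrangian section and with period lattice generated by*
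$$2\pi\operatorname{Re}dz\qquad\text{and}\qquad\operatorname{Re}\big(i\log(z/z_*)\,dz\big) \tag{3}$$
*for some constant $z_*\in\mathbb C^*$.*

*Proof.* We first separate the nodal points. Near a singular fibre there is a fibre-preserving Hamiltonian circle action fixing the nodal points, and we may write $f=(f_1,f_2)$ with $f_1$ its moment map [Z1].

Choose invariant bump functions $\chi_i$ with small disjoint supports, each equal to $1$ near one nodal point. Replace $f_2$ by $f_2+\sum\epsilon_i\chi_i$, with the $\epsilon_i$ small and distinct. The two functions still Poisson commute, and no new critical points appear. The nodal points now lie on different fibres.

Now take a nodal disc. Choose a closed 1-form $\kappa$ on $U$ that vanishes near $p$ and has $\int_{\gamma_2}\kappa=1$. For $h\in C_c^\infty(D)$, the form
$$\omega+d\big((h\circ z)\,\kappa\big)=\omega+z^*dh\wedge\kappa$$
vanishes on the fibres and still satisfies (2). Its periods are obtained by replacing $S$ with $S+h$.

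Let $S_1$ be the first-order Taylor polynomial of $S$ at $0$. Take $h=-\chi(|z|/\epsilon)(S-S_1)$, where $\chi$ is a cutoff equal to $1$ near $0$. Then $\|dh\|_{C^0}=O(\epsilon)$. For small $\epsilon$, Moser's theorem shows that the new form on $X$ is symplectomorphic to $\omega$.

Near $0$ we now have $d(S+h)=\operatorname{Re}(c\,dz)$ for a constant $c$. This gives (3) with $z_*=e^{ic}$. After shrinking $D$, there is a Lagrangian section through a smooth point of the singular fibre. ∎

The next lemma is a form of Vũ Ngọc's uniqueness theorem [VN]. We include the argument because we need the map explicitly.

**Lemma 2.** *Let $U,U'$ be nodal discs over $D$ with the same period lattice and with Lagrangian sections $s,s'$. Then the formula $\Phi(\ell\cdot s(z))=\ell\cdot s'(z)$, for $\ell\in T_z^*D$, extends to a symplectomorphism $U\to U'$.*

*Proof.* The singular fibre minus $p$ is a single orbit, and by (2) its stabiliser is $L_0=2\pi\mathbb Z\operatorname{Re}dz$. The sections therefore identify both $U\setminus\{p\}$ and $U'\setminus\{p'\}$ symplectically with $T^*D/L$. It remains to extend $\Phi$ over $p$.

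Let $\Psi$ identify the two charts (2) on $\{|u|,|v|<2\epsilon\}$. Put $\sigma(z)=(\epsilon,z/\epsilon)$. The Lagrangian sections $\Phi\circ\sigma$ and $\Psi\circ\sigma$ differ near $z=0$ by the action of a closed 1-form $\ell$.

Both $\Phi$ and $\ell\cdot\Psi$ intertwine the Hamiltonian vector fields of $\operatorname{Re}z$ and $\operatorname{Im}z$. For small $|z|$, the fibres in the part $\{u\neq0\}$ of the chart are connected and meet $\sigma$. So the two maps agree there, and by continuity they agree on a punctured neighbourhood of $p$. The map $\ell\cdot\Psi$ is a local symplectomorphism at $p$, so it gives the extension. ∎

## 3. The local model

Consider a family of tensors on a fixed manifold, depending on $R\to\infty$. Call it *moderate* if, on each compact set, each $C^k$ norm is $O(R^m)$ for some $m$. Call it *negligible* if each such norm is $O(R^{-m})$ for every $m$.

**Proposition 3.** *Let $(U,\omega)$ be a nodal disc as in Lemma 1 over $\{|z|<5\delta\}$, where $5\delta<|z_*|/e$. Let $C=\{2\delta<|z|<5\delta\}\subset U$. For all large $R$ there are closed 2-forms $\omega_R,\theta_R$ on $U$ with the following properties.*

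*(a) On $C$ we have $\omega_R=\omega$, $(\omega+i\theta_R)^2=0$, and*
$$\theta_R=R^{-1}dt\wedge d\psi+R\,z^*\beta_0 .$$
*Here $t,\psi\in\mathbb R/2\pi\mathbb Z$ are local angle coordinates for $\omega$, the form $dt\wedge d\psi$ is globally defined on $C$, and $\beta_0$ is a 2-form on the base. None of these depends on $R$.*

*(b) There is a symplectomorphism $(U,\omega_R)\to(U,\omega)$ equal to the identity on $C$.*

*(c) The forms $\omega_R,\theta_R$ are moderate, $\omega_R^2\ge cR^{-2}\omega^2$ for some $c>0$, and $(\omega_R+i\theta_R)^2$ is negligible.*

*Proof.* **Step 1: the Ooguri–Vafa space.** We recall the construction; see [GW, §§2–3]. On $Q=\mathbb R^2\times\mathbb R/2\pi\mathbb Z$ use coordinates $(x_1,x_2,x_3)$, and write $w=x_1+ix_2=re^{i\varphi}$. Put
$$V_0=-\frac{\log r}{2\pi}+W,\qquad W=\frac1\pi\sum_{n\ge1}K_0(nr)\cos nx_3,$$
where $K_\nu$ denotes the modified Bessel function. The function $V_0$ extends harmonically to $Q\setminus\{0\}$, and $V_0-1/(2|x|)$ is smooth at $0$.

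Let $\alpha$ be a connection with $d\alpha=*dV_0$ on a principal $\mathbb R/2\pi\mathbb Z$-bundle over $Q\setminus\{0\}$. Adding one fixed point $p$ over $0$ gives a smooth four-manifold $N\to Q$. For a constant $T$, set $V=V_0+T$ and
$$\sigma_i=dx_i\wedge\alpha+V\,dx_j\wedge dx_k,\qquad (i,j,k)\text{ cyclic}.$$
These forms are closed and extend smoothly to $N$. They satisfy
$$\sigma_i\wedge\sigma_j=2\delta_{ij}V\,dx_1\wedge dx_2\wedge dx_3\wedge\alpha, \tag{4}$$
and they are nondegenerate at $p$ and wherever $V>0$. Neither $N$ nor $\alpha$ depends on $T$.

We take
$$T=\frac{\log(R|z_*|)}{2\pi},\qquad z=\frac wR,\qquad N_R=\{|z|<5\delta\}\subset N .$$
On $N_R$ we have
$$\bar V:=V-W=\frac1{2\pi}\log\frac{|z_*|}{|z|}\ge\frac1{2\pi}.$$
As $r\to\infty$ we have $W\to0$, and for bounded $r$ the function $V_0$ is bounded below. Hence $V\ge1/(4\pi)$ on $N_R$ for large $R$.

The map $z$ is proper, has connected fibres, and has $p$ as its only critical point. By (4), the form
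$$\Omega=R^{-1}(\sigma_1+i\sigma_2)=dz\wedge(\alpha-iV\,dx_3)$$
is holomorphic symplectic for a complex structure on $N_R$. The circle action preserves $\Omega$ and is free off $p$. Its generator contracts with $\Omega$ to $-dz$.

The equivariant holomorphic Darboux theorem gives coordinates at $p$ in which $\Omega=i\,du\wedge dv$ and the action has weights $(1,-1)$. Contracting with the generator gives $z=uv$. Thus $R^{-1}\sigma_1$ and $z$ satisfy (2).

**Step 2: the torus-invariant part.** The curvature of $\alpha$ vanishes on the plane $\{x_3=\pi\}$, so there is a horizontal section $s$ over that plane. For $r>0$ put
$$A=\frac r\pi\sum_{n\ge1}K_1(nr)\sin nx_3,\qquad \bar\alpha=\alpha-A\,d\varphi .$$
The identities $K_0'=-K_1$ and $(xK_1)'=-xK_0$ give $d(A\,d\varphi)=*dW$. Hence
$$d\bar\alpha=*d\bar V=-\frac1{2\pi}d\varphi\wedge dx_3 .$$
Also $s^*\bar\alpha=0$, because $A$ vanishes at $x_3=\pi$.

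Put $t=x_3-\pi$. On the cover where $\varphi$ is single-valued, the connection $\bar\alpha+\frac1{2\pi}(\varphi-\arg z_*)\,dt$ is flat. By adding a constant multiple of $dx_3$ to $\alpha$ at the outset, we make its holonomy trivial. It then equals $d\psi$ for a circle coordinate $\psi$, and we may take $s=\{t=\psi=0\}$.

Define closed forms $\bar\sigma_i$ in the same way as $\sigma_i$, using $\bar\alpha$ and $\bar V$. They satisfy the analogue of (4), and
$$\begin{aligned}
R^{-1}\bar\sigma_1&=\operatorname{Re}\Big[dz\wedge\Big(d\psi+\frac{i}{2\pi}\log\frac z{z_*}\,dt\Big)\Big],\\
R^{-1}\bar\sigma_3&=R^{-1}dt\wedge d\psi+R\,\bar V\,\tfrac i2\,dz\wedge d\bar z .
\end{aligned} \tag{5}$$
In the coordinates $(z,t,\psi)$, the first form is independent of $R$. It has periods (3) and angle coordinates $t,\psi$. The form $dt\wedge d\psi=dx_3\wedge\bar\alpha$ is single-valued.

**Step 3: cutting off.** Let $\mathcal I$ denote the mean-zero antiderivative in $x_3$. The differences
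$$\sigma_i-\bar\sigma_i=dx_i\wedge A\,d\varphi+W\,dx_j\wedge dx_k$$
are closed and have mean zero in $x_3$. By Cartan's formula they equal $d\lambda_i$, where $\lambda_i=\mathcal I\,\iota_{\partial_{x_3}}(\sigma_i-\bar\sigma_i)$. Explicitly,
$$\lambda_1=-(\mathcal IW)\,dx_2,\qquad\lambda_3=(\mathcal IA)\,d\varphi .$$
For $r$ bounded away from $0$, the functions $W,A,\mathcal IW,\mathcal IA$ and all their derivatives are $O(e^{-r/2})$.

Fix a cutoff $\chi(|z|)$ equal to $1$ for $|z|\le\delta$ and to $0$ for $|z|\ge2\delta$. On $N_R$ set
$$\omega_R=R^{-1}\big(\bar\sigma_1+d(\chi\lambda_1)\big),\qquad\theta_R=R^{-1}\big(\bar\sigma_3+d(\chi\lambda_3)\big).$$
For $|z|\le\delta$ these are $R^{-1}\sigma_1$ and $R^{-1}\sigma_3$, so they are smooth across the singular fibre. For $|z|\geq2\delta$ they are given by (5). In between they differ from (5) by negligible forms, in the coordinates $(z,t,\psi)$.

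It follows that $\omega_R$ is symplectic for all $R$ at least some $R_0$. Also $(\omega_R+i\theta_R)^2$ is supported in $\delta\le|z|\le2\delta$ and is negligible there.

The form $\chi\lambda_1$ vanishes on the fibres of $z$. It also vanishes along $s$, since $\mathcal IW$ is a sine series. So the fibres and $s$ are $\omega_R$-Lagrangian. The contribution of $d(\chi\lambda_1)$ to the period of a cycle $\gamma$ is the differential of $\int_\gamma\chi\lambda_1=0$. Therefore $(N_R,\omega_R)$ is a nodal disc with periods exactly (3).

Lemma 2 now gives a symplectomorphism $\Phi_R:(N_R,\omega_R)\to(U,\omega)$. By its defining formula, its restriction to $|z|>2\delta$ is independent of $R$ in the coordinates $(z,t,\psi)$.

**Step 4: passing to a fixed manifold.** Choose a smooth nondecreasing function $\rho(r)$ equal to $0$ near $0$ and to $1$ for $r\ge\delta R_0$. Define a diffeomorphism $\Sigma_R:N_{R_0}\to N_R$ by keeping $\varphi,t,\psi$ fixed and sending
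$$r\longmapsto r\big(1+(R/R_0-1)\rho(r)\big).$$
It is the identity near the singular fibre. For $|z|\ge\delta$ it is the identity in the coordinates $(z,t,\psi)$.

Pull $\omega_R,\theta_R$ back to $U$ by $\Sigma_R\circ\Phi_{R_0}^{-1}$. Then (a) follows from (5), and $\Phi_R\circ\Sigma_R\circ\Phi_{R_0}^{-1}$ is the map required in (b). The last assertion of (c) was shown in Step 3. We check the remaining bounds in three regions.

* Near the singular fibre, where $\Sigma_R$ is the identity, $R\omega_R$ and $R\theta_R$ are affine functions of $T$ with fixed smooth coefficients. Since $V$ increases with $R$, (4) gives $\omega_R^2\ge(R_0/R)^2\omega_{R_0}^2$.
* On the rest of $|z|\le\delta$, the radius $r$ is bounded below. In the coordinates $(r,\varphi,t,\psi)$, the coefficients of $\sigma_i$ and all their derivatives are $O(R\log R)$, and all derivatives of $\Sigma_R$ are $O(R)$. The lower bound follows from (4), because $V\ge1/(4\pi)$ and $\Sigma_R$ does not decrease $r\,dr$.
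* On $|z|\ge\delta$, the forms differ negligibly from (5).

This proves (c). ∎

## 4. A global approximate solution

Let $f:(X,\omega)\to S^2$ be as in Lemma 1. It is a genus-one Lefschetz fibration with 24 singular fibres, so it is smoothly isomorphic to an elliptic fibration of a K3 surface ([LS], [GS, Ch. 8]). In particular, $X$ is simply connected and the fibre class is nonzero in real homology. Orient the base, and hence the fibres.

If we start with a fibration over $\mathbb{RP}^2$, we apply Lemma 1 and Proposition 3 there and pull everything back to $S^2$. Then $X$ carries a free symplectic involution $\tau$ that reverses the orientations of the base and of the fibres. We call this the *equivariant case*.

**Proposition 4.** *For large $R$ there are moderate closed 2-forms $\omega_R,\theta_R$ on $X$ such that $\omega_R$ is symplectomorphic to $\omega$, $\omega_R^2\ge cR^{-2}\omega^2$, and $(\omega_R+i\theta_R)^2$ is negligible. In the equivariant case, $\tau^*\omega_R=\omega_R$, $\tau^*\theta_R=-\theta_R$, and the symplectomorphism commutes with $\tau$.*

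*Proof.* Take disjoint nodal discs $U_j$ as in Proposition 3, with base coordinates $z_j$ and collars $C_j$. Define $\omega_R$ by Proposition 3 on each $U_j$, and as $\omega$ elsewhere. By part (b), it is symplectomorphic to $\omega$.

Put
$$X_0=X\setminus\bigcup_j\{|z_j|\le2\delta\},\qquad X_1=X\setminus\bigcup_j\{|z_j|\le3\delta\}.$$
On $X_0$, action-angle coordinates give local torus actions, which agree up to automorphisms of the torus. Averaging of forms over these actions is therefore globally defined. It commutes with $d$ and with wedge product by $\omega$.

On $C_j$ let $\eta_j=\epsilon_j\,dt\wedge d\psi$, with the sign $\epsilon_j$ chosen so that the fibre integral is $4\pi^2$. This form is torus-invariant and satisfies $\eta_j\wedge\omega=0$. It extends to a closed form on $U_j$, namely $\epsilon_j(R_0\theta_{R_0}-R_0^2z_j^*\tilde\beta_0)$, where $\tilde\beta_0$ is a smooth extension of $\beta_0$ to the disc.

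*Claim. There is a closed torus-invariant 2-form $\eta$ on $X_0$ that satisfies $\eta\wedge\omega=0$ and equals $\eta_j$ for $2\delta<|z_j|\le3\delta$.*

Since the fibre class is nonzero, there is a closed 2-form $\eta'$ on $X$ with fibre integral $4\pi^2$. On $U_j$ it is cohomologous to the extension of $\eta_j$. After adding an exact form, we may assume that the two agree on $|z_j|\le4\delta$.

Similarly, $\omega$ is exact on each $U_j$, so it is cohomologous to a form $\gamma$ that vanishes on all the sets $|z_j|\le4\delta$. We have
$$\int_{X_0}\gamma\wedge\omega=\int_X\omega^2\neq0 .$$
Adding a multiple of $\gamma$ to $\eta'$, we arrange that $\int_{X_0}\eta'\wedge\omega=0$.

On $X_0$, the form $\eta'\wedge\omega$ is compactly supported in the connected manifold $X_1$ and has integral zero. So it is the differential of a compactly supported 3-form on $X_1$. Wedge product with $\omega$ is a pointwise isomorphism from 1-forms to 3-forms, so this 3-form is $\nu\wedge\omega$ for a compactly supported 1-form $\nu$. The average of $\eta'-d\nu$ is the required form $\eta$. This proves the claim.

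In the equivariant case, discs exchanged by $\tau$ have opposite signs $\epsilon_j$. We may therefore replace $\eta$ by $\frac12(\eta-\tau^*\eta)$.

The form $\eta$ is torus-invariant and has nonzero fibre integral, so it is an area form on every fibre. Hence there are unique 2-forms $\beta,\beta'$ on $f(X_0)$ with
$$2\eta\wedge f^*\beta=\omega^2,\qquad2\eta\wedge f^*\beta'=\eta^2 .$$
On $X_0$ define the closed form
$$\theta_R=R^{-1}(\eta-f^*\beta')+R\,f^*\beta .$$
Then $\theta_R^2=\omega^2$. Since the fibres are Lagrangian, $\omega\wedge f^*\beta=\omega\wedge f^*\beta'=0$, so $\theta_R\wedge\omega=0$.

For $2\delta<|z_j|\le3\delta$ we have $\beta'=0$ and, by Proposition 3(a), $\beta=\epsilon_j\beta_0$. So $\theta_R$ agrees there with $\epsilon_j$ times the form of Proposition 3, and we extend it by that form. The estimates follow from Proposition 3(c). Equivariance holds by construction. ∎

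## 5. The exact solution

**Proposition 5.** *For large $R$ there is a smooth closed 2-form $\theta$ on $X$ with $(\omega_R+i\theta)^2=0$. In the equivariant case, $\tau^*\theta=-\theta$.*

*Proof.* Fix a Riemannian metric $g_0$, chosen $\tau$-invariant in the equivariant case. Put $\mu=\omega_R^2$.

**An adapted metric.** Apply the Gram–Schmidt process pointwise, for the wedge product. This gives a 2-form $\hat\theta$, not necessarily closed, with
$$\hat\theta\wedge\omega_R=0,\qquad\hat\theta^2=\mu,$$
such that $\varepsilon:=\theta_R-\hat\theta$ is negligible.

The form $\omega_R+i\hat\theta$ has type $(2,0)$ for a unique almost complex structure $J$. Up to sign, $J=\omega_R^{-1}\hat\theta$, so $J$ is moderate by the lower bound on $\mu$.

The Hermitian metric $g=g_0+g_0(J\cdot,J\cdot)$ is moderate and satisfies $g\ge g_0$. So its inverse and its curvature are moderate. The Sobolev norms of $g$ and $g_0$ are then equivalent, with constants polynomial in $R$. The forms $\omega_R$ and $\hat\theta$ are $g$-self-dual, being the real and imaginary parts of a $(2,0)$-form.

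**The linear problem.** For a self-dual form $\xi$ with harmonic part $h$, put
$$P\xi=h+2dd^*G\xi,$$
where $G$ is the Green operator of $g$. On self-dual forms, $\Delta=2(dd^*)^+$. Therefore $P\xi$ is closed and $(P\xi)^+=\xi$.

By Stokes' theorem, the self-dual and anti-self-dual parts of an exact 2-form have equal $L^2$ norms. This gives a bound that needs no eigenvalue estimate:
$$\|P\xi\|_{L^2(g)}\le\sqrt2\,\|\xi\|_{L^2(g)} . \tag{6}$$
Moreover, $\zeta=P\xi$ satisfies $\zeta+*\zeta=2\xi$, and so
$$(d+d^*)\zeta=-2*d\xi. \tag{7}$$

Applying the Weitzenböck formula to $\nabla^k\zeta$ and commuting derivatives gives
$$\|\nabla^{k+1}\zeta\|_{L^2(g)}\le\|\nabla^k(d+d^*)\zeta\|_{L^2(g)}+C_k\|\zeta\|_{H^k(g)}.$$
Here $C_k$ is bounded polynomially in terms of the curvature of $g$ and finitely many of its derivatives, and hence by a power of $R$.

Write $\|\cdot\|$ for the $H^4(g_0)$ norm. Induction on $k$, starting from (6) and using (7), shows that the operator norm of $P$ for $\|\cdot\|$ is bounded by a power of $R$.

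**The nonlinear problem.** We look for $\theta=\theta_R+\zeta=\hat\theta+(\varepsilon+\zeta)$ with $\zeta$ closed. It suffices to solve
$$(\varepsilon+\zeta)^+=-\frac{(\varepsilon+\zeta)^2}{2\mu}\,\hat\theta. \tag{8}$$
Indeed, wedging (8) with $\omega_R$ gives $\theta\wedge\omega_R=0$, and wedging it with $2\hat\theta$ gives $\theta^2=\mu$.

With $\zeta=P\xi$, equation (8) becomes
$$\xi=\mathcal F(\xi):=-\varepsilon^+-\frac{(\varepsilon+P\xi)^2}{2\mu}\,\hat\theta .$$
In dimension four, $H^4(g_0)$ is closed under multiplication, with a fixed constant. So there is an $m$ such that, for large $R$,
$$\|\mathcal F(\xi)-\mathcal F(\xi')\|\le R^m\big(\|\varepsilon\|+\|\xi\|+\|\xi'\|\big)\|\xi-\xi'\| .$$
Both $\|\varepsilon\|$ and $\|\mathcal F(0)\|$ decay faster than every power of $R$. Hence, for large $R$, $\mathcal F$ is a contraction of the ball of radius $R^{-m-1}$ in the space of self-dual $H^4$ forms. Its fixed point satisfies $\|\xi\|\le2\|\mathcal F(0)\|$.

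In the equivariant case, $\tau^*J=-J$, so $g$ is invariant and $\mathcal F$ preserves anti-invariant forms. The fixed point is therefore anti-invariant.

**Regularity.** By Sobolev embedding, $\zeta$ is of class $C^{1,1/2}$, with norm decaying faster than every power of $R$. Substituting $\xi=\mathcal F(\xi)$ in (7) gives
$$(d+d^*)\zeta=2*d\Big(\varepsilon^++\frac{(\varepsilon+\zeta)^2}{2\mu}\,\hat\theta\Big).$$
This is a first-order quasilinear system for $\zeta$ with smooth coefficients. For large $R$, its symbol at $\zeta$ is arbitrarily close, in the $g$-norm, to the injective symbol of $d+d^*$. Elliptic regularity shows that $\zeta$ is smooth. ∎

**Proof of Theorem A.** Fix a large $R$ and transport $\theta$ by the symplectomorphism of Proposition 4. This solves (1).

The form $\Omega=\omega+i\theta$ is closed, with $\Omega^2=0$ and $\Omega\wedge\bar\Omega>0$. Its kernel is thus an involutive complex distribution. It defines a complex structure for which $\Omega$ is holomorphic symplectic. Since $X$ is simply connected, this is a K3 surface.

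By Siu's theorem the surface is Kähler. By Yau's theorem, each Kähler class of volume $\int\omega^2$ contains a unique Kähler form $\kappa$ with $\kappa^2=\omega^2$ (see [BHPV] for both theorems). Then $(\omega,\theta,\kappa)$ is a hyperkähler triple. So $\omega$ is a Ricci-flat Kähler form for the complex structure $I$ with holomorphic 2-form $\theta+i\kappa$. This proves part 1.

In the equivariant case, $\tau^*\Omega=\bar\Omega$, so $\tau$ is antiholomorphic. If $\kappa_0$ is a Kähler form, so is $\kappa_0-\tau^*\kappa_0$. Choose $\kappa$ in a multiple of this class. Uniqueness gives $\tau^*\kappa=-\kappa$.

Thus $\tau^*(\theta+i\kappa)=-(\theta+i\kappa)$, and $\tau$ is a free $I$-holomorphic involution preserving $\omega$. The quotient is an Enriques surface, on which $\omega$ is a Ricci-flat Kähler form. This proves part 2. ∎

## 6. Proof of Theorem B

Necessity follows from the table in §1, from [LMN], and from Theorem A. In item 2 we take $F$ to be Poincaré dual to the fibre.

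Sufficiency in item 1 is proved in [LMN], and in item 4 there is nothing to prove. We treat items 2 and 3 together, using standard facts about K3 and Enriques surfaces from [BHPV, Ch. VIII].

**Step 1: lattices.** In the K3 case, let $a=[\omega]$, take $F$ primitive, and put $\mathcal W=\{a,F\}^\perp\subset\Lambda_{\mathbb R}$.

In the Enriques case, let $q:X\to Y$ be the K3 cover of the given surface $Y$. Let $\tau$ be the covering involution and $a$ the class of the pulled-back Kähler form. There is a decomposition
$$\Lambda=M\oplus M\oplus\mathsf U,\qquad\tau^*(x,y,u)=(y,x,-u),$$
where $\mathsf U$ is the hyperbolic plane and $M$ is even unimodular of signature $(1,9)$.

Let $F,F'$ be the standard basis of $\mathsf U$, so $F^2=0$ and $F\cdot F'=1$. Write $\Lambda^\pm$ for the eigenlattices of $\tau^*$. Then $a\in\Lambda^+_{\mathbb R}$. Put $\mathcal W=\Lambda^-_{\mathbb R}\cap F^\perp$.

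In both cases, scale the holomorphic 2-form so that its class $b+ic$ satisfies $b\cdot F=0$ and $b^2=c^2=a^2$. Then $b\in\mathcal W$.

By the local Torelli theorem we can deform the K3 or Enriques surface slightly, keeping $a$ of type $(1,1)$, so that $b$ spans a very general line in $\mathcal W$. This means that a lattice vector orthogonal to $b$ is orthogonal to all of $\mathcal W$.

For a small deformation, $a$ remains a Kähler class and $\omega$ tames the new complex structure. So the segment from $\omega$ to the new Ricci-flat Kähler form in the class $a$ consists of symplectic forms. By Moser's theorem we may replace $\omega$ by that form.

Rotate to the complex structure on $X$ whose holomorphic 2-form $\Omega$ has real part $\omega$ and class $a+ib$. Its Picard lattice is $\Lambda\cap a^\perp\cap\mathcal W^\perp$.

* In the K3 case, $\mathcal W^\perp=\mathbb Ra\oplus\mathbb RF$, so the Picard lattice is $\mathbb ZF$.
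* In the Enriques case, $\mathcal W^\perp=\Lambda^+_{\mathbb R}\oplus\mathbb RF$. A Picard class therefore has the form $(y,y,nF)$, with square $2y^2\in4\mathbb Z$. It is orthogonal to $a$, so this square is negative unless $y=0$.

In both cases the Picard lattice is negative semidefinite, contains $F$, and contains no class of square $-2$.

**Step 2: the elliptic fibration.** By Riemann–Roch, one of $\pm F$ has at least two independent sections. The surface is not projective, so it has algebraic dimension one. It therefore has an elliptic fibration $f:X\to\mathbb P^1$, and every curve lies in a fibre [BHPV, Ch. VI].

There are no multiple fibres, since $X$ is a K3 surface. There are no reducible fibres, since there are no $(-2)$-classes. So each singular fibre is a nodal or cuspidal cubic. One of $\pm F$ is a sum of fibres and $F$ is primitive, so the fibre class is $\pm F$. The fibres are Lagrangian for $\omega=\operatorname{Re}\Omega$.

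**Step 3: descent to the Enriques surface.** Here $\tau$ is antiholomorphic. It permutes the fibres and induces an antiholomorphic involution of $\mathbb P^1$. We claim that this involution is free.

Otherwise it fixes a circle. Let $E$ be a smooth fibre over that circle, and let $K=E/\tau\subset Y$. Moving along the circle displaces $K$ from itself. By Wu's formula,
$$w_2(Y)\cdot K=K\cdot K=0\pmod2.$$

Identify homology with cohomology. Since $\tau_*F'=-F'$, the class $q_*F'$ is torsion. The torsion subgroup of $H^2(Y;\mathbb Z)$ is $\{0,c_1(Y)\}$, so $q_*F'$ reduces mod 2 to $0$ or to $w_2(Y)$. Since $E=q^{-1}(K)$, we obtain
$$1\equiv E\cdot F'\equiv K\cdot q_*F'\equiv0\pmod2,$$
a contradiction.

Thus $f$ descends to a Lagrangian fibration $Y\to\mathbb{RP}^2$. Over small discs it is isomorphic to $f$.

**Step 4: removing cusps.** This step is local on the base, and in the Enriques case we carry it out on $Y$. Over a small closed disc, a neighbourhood $U$ of a cuspidal fibre has Weierstrass form
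$$y^2=x^3+a_4(z)x+a_6(z),\qquad\Omega=h(z)\,dz\wedge\frac{dx}y .$$
Here $h$ has no zeros, $a_4(0)=a_6(0)=0$, and $a_6'(0)\neq0$ because the total space is smooth. We may assume that $0$ is the only critical value and the only zero of $a_6$.

Replace $a_4$ by $a_4+\epsilon$. For small $\epsilon\ne0$, the total space is smooth and the same formula defines a holomorphic symplectic form. There are no cusps, since $a_4+\epsilon$ and $a_6$ have no common zero.

By Ehresmann's theorem, we can identify these total spaces with $U$, smoothly in $\epsilon$, and compatibly with the projections over a boundary annulus. This gives fibrations $f_\epsilon$ of $U$, equal to $f$ over the annulus. Their fibres are Lagrangian for symplectic forms $\omega_\epsilon$ that converge to $\omega$.

The group $H^2(U;\mathbb R)$ is detected by the fibre. So $\omega_\epsilon-\omega=d\lambda_\epsilon$, with $\lambda_\epsilon\to0$ in $C^1$. Let $\chi$ be a function on the disc that equals $1$ inside the annulus's inner circle and $0$ near the boundary. Consider
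$$\omega+d\big((\chi\circ f_\epsilon)\lambda_\epsilon\big).$$
This form equals $\omega_\epsilon$ near the singular fibres and $\omega$ near $\partial U$. It vanishes on all fibres of $f_\epsilon$. For small $\epsilon$, its extension by $\omega$ is symplectomorphic to $\omega$, by Moser's theorem.

Every critical point is now a holomorphic Morse point, near which the symplectic form is the real part of a holomorphic one. By Vey's isochore Morse lemma [Ve], it has the form (2) for a suitable coordinate on the base. So the fibration is almost toric. ∎

## 7. Proofs of Theorem C and Corollary D

We need one more lemma, for the last row of the table.

**Lemma 6.** *The total space of a regular Lagrangian torus bundle over the torus or the Klein bottle is symplectomorphic to an infranilmanifold whose symplectic form lifts to a left-invariant form.*

*Proof.* In the Klein bottle case, pass to the double cover over the torus, with deck involution $\tau$.

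By [Mi], the base torus is $\mathbb R^2/\Gamma$, where $\Gamma$ is a lattice in the simply transitive unipotent group
$$G_k=\{(p_1,p_2)\mapsto(p_1+kbp_2+a,\ p_2+b):a,b\in\mathbb R\}$$
for some $k\in\mathbb R$. The $G_k$-invariant 1-forms are spanned by the closed forms $e_1=dp_1-kp_2\,dp_2$ and $e_2=dp_2$. The involution of the base preserves this span, because its affine lift normalises $\Gamma$ and hence its Zariski closure $G_k$.

In local action-angle coordinates,
$$\omega=e_1\wedge dq_1+e_2\wedge(dq_2+kp_2\,dq_1).$$
Define vertical vector fields by $\iota_{Z_i}\omega=-e_i$. By a *connection* we mean a pair of torus-invariant 1-forms $A_1,A_2$ with $A_i(Z_j)=\delta_{ij}$. Connections exist by a partition of unity on the base.

Locally, $A_1-dq_1$ and $A_2-dq_2-kp_2\,dq_1$ are pulled back from the base. Hence so are the global forms
$$dA_1,\qquad dA_2-ke_2\wedge A_1,\qquad\omega-\sum e_i\wedge A_i .$$
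Adding 1-forms from the base, first to $A_1$ and then to $A_2$, we arrange that
$$dA_1=c_1\,e_1\wedge e_2,\qquad dA_2=ke_2\wedge A_1+c_2\,e_1\wedge e_2 \tag{9}$$
for some constants $c_1,c_2$.

The connections satisfying (9) for some constants form an affine space. They are exactly those for which the coframe $e_1,e_2,A_1,A_2$ has constant structure coefficients, so $\tau$ acts on this space. By averaging, choose a connection fixed by $\tau$. Then $\tau$ preserves the span of the coframe and the form $\sum e_i\wedge A_i$.

Equations (9) are the structure equations of a nilpotent Lie algebra. So the universal cover is a nilpotent Lie group with this left-invariant coframe, and the deck group acts by left translations. The involution $\tau$ lifts to an affine map whose linear part has finite order. The original manifold is therefore an infranilmanifold.

Finally, write $\omega=\sum e_i\wedge A_i+f^*\beta$. Move $\beta$ linearly to the cohomologous constant multiple of $e_1\wedge e_2$. This changes neither $\omega^2$ nor $[\omega]$, and it preserves $\tau$-invariance. Moser's theorem completes the proof. ∎

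**Proof of Theorem C.** Only sufficiency needs proof. The four families in Theorem B contain no common diffeomorphism type, so both manifolds belong to the same family.

*Family 1.* Cohomologous symplectic forms on rational or ruled surfaces and their blow-ups are symplectomorphic. This is due to McDuff, Lalonde–McDuff and Li–Liu; see [Li, Thm. 3.5].

*Families 2 and 3.* Both forms are Kähler by Theorem A. Two cohomologous Kähler forms on the K3 manifold are symplectomorphic [To, Prop. 2.1], and the same holds on the Enriques manifold [LN, Thm. 1.9]. These results allow the two complex structures to differ.

*Family 4.* By Lemma 6 we may assume that both manifolds are infranilmanifolds with invariant forms. Every isomorphism between fundamental groups of infranilmanifolds is induced by an affine diffeomorphism [LR]. These manifolds are aspherical, so the given diffeomorphism is homotopic to an affine one.

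We may thus regard $\omega$ and $\omega'$ as cohomologous invariant forms on one infranilmanifold. The square of $(1-s)\omega+s\omega'$ is invariant and has integral $[\omega]^2\ne0$, so it vanishes nowhere. Moser's theorem applies. ∎

**Proof of Corollary D.** The diffeomorphism group of the K3 manifold has image $O^+(\Lambda)$ in the isometry group of $\Lambda$ [Bo, Do90]. Every class of positive square is a Kähler class for some complex structure, by surjectivity of the period map. The bijection now follows from Theorems B and C.

An integral Kähler class is ample, by Kodaira's embedding theorem. By Eichler's criterion, $O^+(\Lambda)$ acts transitively on primitive vectors of a given square. This gives the last assertion. ∎
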